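# Derived categories of Enriques surfaces and Gushel–Mukai threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the derived category of every complex Enriques surface is the complement of two exceptional bundles in a categorical resolution of a Gushel–Mukai threefold with ten, possibly infinitely near, double points. For an unnodal surface these are ten distinct ordinary double points. Thus the decomposition found by Hosono and Takagi for Reye congruences and Artin–Mumford double solids has a counterpart for all Enriques surfaces.

## 1. Introduction

The ground field is $\mathbb C$.

### 1.1. Classical background

The quartic double solid $Y$ of Artin and Mumford [AM] has ten ordinary double points. Projection from one of them makes it birational to a conic bundle over $\mathbb P^2$ which degenerates along two cubics. The web of quadrics defining $Y$ also defines an Enriques surface $X$, its Reye congruence. Hosono and Takagi [HT] proved a conjecture of Ingalls and Kuznetsov [IK] about this pair: if the branch quartic contains no line, then a categorical resolution of $Y$ decomposes as
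$$\mathcal D_Y=\langle D^b(X),\mathcal O(1),\mathcal O(2)\rangle. \tag{1.1}$$

Reye congruences contain smooth rational curves and depend on nine parameters, whereas Enriques surfaces depend on ten. We remove all restrictions on $X$. To do so, we replace the double solid by a Fano threefold of degree ten.

### 1.2. Statement of the main result

A threefold singularity is *of type A* if it is analytically $uv+z^2+t^{n+1}=0$ with $n\ge1$. Equivalently, it is an isolated hypersurface singularity whose tangent cone is a quadric of rank at least three. Its blow-up has an irreducible quadric as exceptional divisor. If $n\le2$ the blow-up is smooth. Otherwise it has one singular point, of type A with $n$ replaced by $n-2$.

Let $Y$ be a projective threefold with only such singularities. Repeatedly blowing up singular points gives a resolution $\widetilde Y\to Y$. If this takes $k$ blow-ups, we say that $Y$ *has $k$ double points, possibly infinitely near*. Let $E_1,\dots,E_k\subset\widetilde Y$ be the total transforms of the exceptional divisors, and set
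$$\mathcal D_Y:={}^\perp\langle\mathcal O_{E_k}(E_k),\dots,\mathcal O_{E_1}(E_1)\rangle\subset D^b(\widetilde Y).$$
For ordinary double points $\mathcal O_{E_i}(E_i)=\mathcal O_{\mathbb P^1\times\mathbb P^1}(-1,-1)$, so this is the categorical resolution used in (1.1).

A *Gushel–Mukai threefold* is here a three-dimensional intersection of $\mathrm G(2,5)\subset\mathbb P^9$ with two hyperplanes and a quadric. We write $\mathcal U$ for the tautological subbundle of rank two.

**Theorem 1.2.1.** *For every Enriques surface $X$ there is a Gushel–Mukai threefold $Y$ with the following properties.*

1. *$Y$ has only singularities of type A, and has ten double points, possibly infinitely near. It is $\mathbb Q$-factorial of Picard number one, and $\mathrm{Br}(\widetilde Y)\neq0$.*
2. *There is a fully faithful Fourier–Mukai functor $\Phi\colon D^b(X)\to\mathcal D_Y$ such that*
$$\mathcal D_Y=\langle\Phi(D^b(X)),\ \mathcal U,\ \mathcal O\rangle .$$
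3. *If $X$ contains no smooth rational curve, the singularities of $Y$ are ten ordinary double points.*

We do not decide whether infinitely near points can always be avoided. We also make no claim about ten-nodal Gushel–Mukai threefolds other than those constructed below.

### 1.3. Two cubics and a Brauer class

The Jacobian $J$ of an elliptic fibration on $X$ is a blow-up of $\mathbb P^2$. The surface $X$ defines a Brauer class on $J$, ramified along two fibres, whose images are two plane cubics. We show that $D^b(X)$ is the nontrivial component of a conic bundle with this class.

Models of the conic bundle over $\mathbb P^2$ come from symmetric determinantal equations of the union of the two cubics. These equations have two possible shapes. One is that of Artin and Mumford, and the other leads to a Gushel–Mukai threefold. A count in $\mathrm{Num}(X)/2$ shows that, for a suitable fibration, the second shape occurs.

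### 1.4. Relations with previous works

Li, Nuer, Stellari and Zhao [LNSZ] reproved (1.1) for general Artin–Mumford double solids. Rennemo [Re] studied the homological projective dual of $\mathrm{Sym}^2\mathbb P(V)$, whose linear sections include the Reye congruences. Iliev, Katzarkov and Przyjalkowski [IKP] conjectured, on the evidence of mirror symmetry, that a Fano threefold $V_{10}$ with ten singular points has an Enriques surface as a semiorthogonal component. Theorem 1.2.1 produces such threefolds, for every Enriques surface. Smooth Fano varieties with the derived category of a general Enriques surface as a component were constructed in dimension six by Kuznetsov [K2] and in dimension four by Tufo [Tu].

Several ingredients are borrowed.

- General Enriques surfaces are related to Clifford algebras on $\mathbb P^2$ in [KP2] and [BCW].
- The moduli argument in 4.1 follows Bridgeland [Br] and Căldăraru [Ca].
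- The lattice in 3.1 underlies Nikulin's root invariant [Ni].
- The flop in 6.2 is described for a general one-nodal threefold by Debarre, Iliev and Manivel [DIM].
- Categorical resolutions of one-nodal Gushel–Mukai varieties are studied in [GRZ]. No novelty is claimed for the one-nodal case of the comparison in Section 7.

### 1.5. Structure of the paper

Section 2 collects general results. In Section 3 we choose the elliptic fibration, and in Section 4 we compute the derived categories of the conic bundles. Section 5 treats the determinantal equations. We construct $Y$ in Section 6 and prove Theorem 1.2.1 in Section 7.

**Convention.** Functors between derived categories are derived, and pull-backs are usually omitted from the notation. If $\mathcal S\subset\mathcal T$ is admissible, then $\mathcal T/\mathcal S$ is equivalent to either orthogonal of $\mathcal S$. We write $h$ for the class of a line in $\mathbb P^2$ and $\Omega$ for $\Omega^1_{\mathbb P^2}$.

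## 2. Basic general results

### 2.1. Categorical resolutions and flops

**Lemma 2.1.1.** *Let $Y$ be a projective threefold with singularities of type A. The sheaves $\mathcal O_{E_k}(E_k),\dots,\mathcal O_{E_1}(E_1)$ form an exceptional collection. Pull-back embeds $\mathrm{Perf}(Y)$ fully faithfully into $\mathcal D_Y$, and the Serre functor of $\mathcal D_Y$ acts on the image as $-\otimes\omega_Y[3]$.*

*Proof.* The singularities are rational, so at each stage pull-back is fully faithful on perfect complexes. The exceptional quadric $E$ of one blow-up satisfies $H^\bullet(\mathcal O_E)=\mathbb C$ and $H^\bullet(\mathcal O_E(E))=0$. Hence the perfect complex $\mathcal O_E(E)$ is exceptional and right orthogonal to all pull-backs.

We have $K_{\widetilde Y}=K_Y+\sum E_i$. So the cokernel of $\omega_Y\to\omega_{\widetilde Y}$ is filtered by the sheaves $\mathcal O_{E_i}(E_1+\dots+E_i)\simeq\mathcal O_{E_i}(E_i)$. For $G\in\mathcal D_Y$ and $A\in\mathrm{Perf}(Y)$ this gives
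$$\mathrm{Hom}(G,A\otimes\omega_Y[3])=\mathrm{Hom}(G,A\otimes\omega_{\widetilde Y}[3])=\mathrm{Hom}(A,G)^*. \qquad\square$$

**Theorem 2.1.2** (Bondal–Orlov [BO]).

1. *A Fourier–Mukai functor $\Phi\colon D^b(Z)\to D^b(Z')$ of smooth projective varieties is fully faithful if $\mathrm{Hom}(\Phi\mathcal O_x,\Phi\mathcal O_x)=\mathbb C$, and $\mathrm{Hom}^i(\Phi\mathcal O_x,\Phi\mathcal O_y)=0$ unless $x=y$ and $0\le i\le\dim Z$.*
2. *For an Atiyah flop of smooth projective threefolds, pull-back to the common blow-up followed by push-forward is an equivalence.*

The flop functor is local over the base of the flop. It sends a line bundle of degree $0$ or $-1$ on each flopping curve to its strict transform.

### 2.2. Conic bundles

Let $B$ be a smooth projective surface and $q\colon \mathsf S^2\mathcal E\to\mathcal L$ a nowhere vanishing quadratic form of rank three, with reduced discriminant $C$. Let $\pi\colon T\to B$ be the conic bundle and $\mathcal B$ the even Clifford algebra. We use three standard facts.

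**(C1)** The generic conic and $\mathcal B$ have the same class in $\mathrm{Br}\,\mathbb C(B)$. Its residue along a component $D$ of $C$ is the discriminant of the nondegenerate part of $q$ over $\mathbb C(D)$. Where $q$ has corank one, the quotient of $\mathcal B|_C$ by its radical is the algebra of the corresponding étale double cover.

**(C2)** At a point of corank one, $q$ is analytically $uv-gw^2$, where $g$ is an equation of $C$, and the residues are unramified there. At a point of corank two where $C$ has an ordinary node, the form splits off a binary form whose linear part is a pencil without base points. Then $T$ is smooth over that point, and the residues on both branches are ramified. The same splittings describe the singularities of quadric bundles of any rank.

**(C3)** By [K1], a Fourier–Mukai functor identifies $D^b(B,\mathcal B)$ with a complement of $\pi^*D^b(B)$ in $D^b(T)$. The odd Clifford part $\mathcal B_1$ is an invertible bimodule with square $\mathcal B\otimes\mathcal L$. The top-degree pairing gives
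$$\omega_{\mathcal B}:=\mathcal Hom(\mathcal B,\omega_B)\simeq\mathcal B_1\otimes\mathcal L\otimes\det\mathcal E^{-1}\otimes\omega_B .$$
So $\tau:=-\otimes_{\mathcal B}\omega_{\mathcal B}$ is an exact autoequivalence with $\tau^2\simeq-\otimes\mathcal O(2K_B+C)$. It does not change the underlying $\mathcal O_B$-module locally, and it equals $-\otimes\omega_B$ away from $C$. If $T$ is smooth, then $\mathcal B$ has finite global dimension and $\tau[2]$ is the Serre functor.

## 3. Elliptic fibrations on Enriques surfaces

Fix an Enriques surface $X$, with K3 cover $\mu\colon\widetilde X\to X$ and involution $\sigma$. For the standard facts used in this section, see [CD].

### 3.1. Roots and spherical objects

The space $\mathbb E:=\mathrm{Num}(X)/2$ has dimension ten. It carries the nondegenerate quadratic form $\mathfrak q(x)=x^2/2$, of Arf invariant zero. The isometry group of $\mathrm{Num}(X)$ surjects onto $\mathrm O(\mathfrak q)$. Hence nonzero isotropic classes lift to primitive isotropic vectors, and anisotropic classes lift to vectors of square $-2$.

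Write $\bar c(G)\in\mathbb E$ for the first Chern class of $G\in D^b(X)$. Riemann–Roch gives
$$\chi(G,G')\equiv\bar c(G)\cdot\bar c(G')\pmod 2\qquad\text{if both ranks are even.}\tag{3.1}$$

Let $\Lambda:=(1-\sigma^*)\,\mathrm{Pic}\,\widetilde X$, with the form $\langle n,n'\rangle=-\frac12\,n\cdot n'$. This is a positive definite integral lattice of rank at most ten. Define
$$\theta\colon\Lambda\to\mathbb E,\qquad\theta(D-\sigma^*D)=\mu_*D .$$
This is well defined because invariant line bundles descend to $X$. For $n=D-\sigma^*D$ we have
$$(\mu_*D)^2=2D^2+\langle n,n\rangle. \tag{3.2}$$
So $\Lambda$ is even and $\theta$ preserves the quadratic forms modulo two.

Let $R\subset\Lambda$ be spanned by the *roots*, that is, the vectors of norm two. Let $\Delta\subset\mathbb E$ be the set of images of roots. A smooth rational curve on $X$ splits on $\widetilde X$, so its class lies in $\Delta$.

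**Lemma 3.1.1.** *If $\Delta\ne\emptyset$, then $X$ contains a smooth rational curve.*

*Proof.* Let $D-\sigma^*D$ be a root. After adding a pull-back to $D$, we may assume $(\mu_*D)^2=-2$. Then $D^2=-2$ by (3.2), so $\pm D$ is effective. The effective divisor $\pm\mu_*D$ has negative square. It therefore contains a curve of negative square, which is smooth and rational. $\square$

**Lemma 3.1.2.** *Let $G\in D^b(X)$ satisfy $G\otimes\omega_X\simeq G$. Suppose that $\mathrm{Hom}^i(G,G)$ has dimension $1$ for $i=0,2$, dimension $e\le1$ for $i=1$, and vanishes otherwise. Then $G$ has even rank and $\bar c(G)\in\Delta$.*

*Proof.* We have $\mathrm{End}(\mu^*G)=\mathbb C\times\mathbb C$, and $\sigma$ exchanges the factors. Hence $\mu^*G=W\oplus\sigma^*W$, and
$$\mathrm{Hom}^\bullet(G,G)\simeq\mathrm{Hom}^\bullet(W,W)\oplus\mathrm{Hom}^\bullet(W,\sigma^*W)$$
as graded vector spaces. By Serre duality the first summand contains the parts of degree $0$ and $2$.

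Put $n=c_1(W)-\sigma^*c_1(W)$. Riemann–Roch on $\widetilde X$ gives $\langle n,n\rangle=\chi(W,W)-\chi(W,\sigma^*W)=2\pm e$. Since $\Lambda$ is even, $n$ is a root. Finally $\theta(n)=\bar c(G)$. $\square$

### 3.2. Choice of the fibration

For a nonzero isotropic $f\in\mathbb E$ and a subset $\Sigma\subset\Delta\cap f^\perp$, put
$$\mathcal H(f,\Sigma):=\{\lambda\in\mathbb E\mid \mathfrak q(\lambda)=\lambda\cdot f=1,\ \lambda\perp\Sigma\}.$$
Join two elements of $\Sigma$ when their product is $1$. We call $\Sigma$ *small* if it is connected or has at most seven elements.

**Proposition 3.2.1.** *There is an elliptic fibration on $X$, with half-fibre class $f\in\mathbb E$, such that:*

(a) *both half-fibres are irreducible;*

(b) *for every small $\Sigma\subset\Delta\cap f^\perp$, the set $\mathcal H(f,\Sigma)$ is empty or not contained in $\Delta$.*

*Proof.* A reducible half-fibre is a cycle of $k\ge2$ rational curves. Its preimage is a cycle $D_1,\dots,D_{2k}$ with $\sigma(D_j)=D_{j+k}$. The vector $\sum_{j\le k}(D_j-D_{j+k})$ lies in $R$, has norm four by (3.2), and maps to $f$. So (a) follows from the condition

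(a′) $f$ is not the image of a vector of norm four in $R$.

Conditions (a′) and (b) are preserved by reflections in smooth rational curves, because these lift to reflections of $R$. Up to sign and such reflections, every primitive isotropic vector is nef, and so is the class of a half-fibre. It is therefore enough to find a nonzero isotropic $f\in\mathbb E$ satisfying (a′) and (b). Put $P:=\theta(R)$.

**Case 1: there is $\phi\in P^\perp$ with $\phi\notin\Delta\cup\{0\}$.** Choose an isotropic $f$ with $f\cdot\phi=1$. Then $f\notin P$, which gives (a′). Exactly one of $\phi$ and $\phi+f$ is anisotropic, and it lies in every $\mathcal H(f,\Sigma)$. Neither lies in $\Delta$, since $\phi+f\notin P$.

If Case 1 fails, the nonzero vectors of $P^\perp$ are anisotropic and mutually orthogonal. Hence $\dim P^\perp\le1$.

**Case 2: $P=\mathbb E$.** Then $R/2R\simeq\mathbb E$. So $R$ has rank ten and its components are of types $A_{2k}$, $E_6$, $E_8$. The lattices $A_{10}$, $A_8\oplus A_2$ and $E_8\oplus A_2$ have determinant $3$ modulo $8$, hence Arf invariant one, and are excluded. Therefore $R=R_1\oplus R_2$ with ranks four and six.

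Choose nonzero isotropic vectors $\xi_i\in P_i:=\theta(R_i)$ and put $f=\xi_1+\xi_2$. Every preimage of $f$ in $R$ has norm at least eight, so (a′) holds. Since $\Delta\subset P_1\cup P_2$, both $\xi_i$ are orthogonal to $\Delta\cap f^\perp$. Suppose $\lambda\in\mathcal H(f,\Sigma)\cap\Delta$, say $\lambda\in P_1$. Then $\lambda+\xi_2$ lies in $\mathcal H(f,\Sigma)$ but not in $P_1\cup P_2$.

**Case 3: $P^\perp=\{0,\lambda_0\}$ with $\lambda_0\in\Delta$.** We shall take $f\cdot\lambda_0=1$, which gives (a′). Let $R'$ be spanned by the roots whose image is not $\lambda_0$. They are orthogonal to a root over $\lambda_0$, so $\operatorname{rank}R'\le9$. Put $P':=\theta(R')$.

Suppose first that $P'\neq P$. Then $P'$ is nondegenerate of dimension eight, and $P'^\perp=\langle\lambda_0,\phi\rangle$ with $\lambda_0\cdot\phi=1$. Choose a nonzero $\xi\in P'$ such that $f=\lambda_0+\phi+\xi$ is isotropic. One of $\phi$ and $\phi+f=\lambda_0+\xi$ lies in every $\mathcal H(f,\Sigma)$. Neither lies in $P'\cup\{\lambda_0\}$, which contains $\Delta$.

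Now suppose that $P'=P$. Then $R'/2R'\simeq\lambda_0^\perp$, whose radical is spanned by the anisotropic vector $\lambda_0$. So one component of $R'$ is $A_5$, $E_7$ or $A_9$, and the others have odd determinant. (A component $A_1$ is excluded by the definition of $R'$.) For any $\xi$ orthogonal to $f$, $\lambda_0$ and $\Sigma$, we have
$$\lambda_\xi:=\lambda_0+\xi+\mathfrak q(\xi)f\in\mathcal H(f,\Sigma).$$
If $\mathfrak q(\xi)=1$, then $\lambda_\xi\notin P$.

If $R'$ is reducible, let $P_2$ be the image of a component of odd determinant. Choose anisotropic vectors $\xi\in P_2$ and $\xi'\in P_2^\perp$ with $\xi'\cdot\lambda_0=1$. This is possible because $P_2^\perp$ has dimension at least six and is spanned by anisotropic vectors. Put $f=\xi+\xi'$. Then $\xi$ is orthogonal to $\Delta\cap f^\perp$, and $\lambda_\xi\notin\Delta$.

If $R'=A_9$, identify $P$ with the even subsets of a set of ten elements. Then $\Delta$ consists of the pairs and the whole set $\lambda_0$. Split the set into halves $I$ and $I'$, and choose $f$ with $f\cdot\xi\equiv|\xi\cap I|$ on $P$. The space $\langle f,\lambda_0\rangle^\perp\simeq(A_4\oplus A_4)/2$ has Arf invariant zero. Hence $\langle f,\lambda_0\rangle$ is hyperbolic, and $f$ is isotropic.

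A small $\Sigma$ consists of pairs inside $I$ or inside $I'$, and it does not span both summands. So some nonempty even subset $\xi$ of $I$ or of $I'$ is orthogonal to $\Sigma$. If $|\xi|=2$, then $\lambda_\xi\notin P$. If $|\xi|=4$, then $\lambda_\xi$ has six elements. In both cases $\lambda_\xi\notin\Delta$. $\square$

### 3.3. The Jacobian and its Brauer class

Fix a fibration $\varphi\colon X\to\mathbb P^1$ as in Proposition 3.2.1. Its Jacobian $J\to\mathbb P^1$ is a rational elliptic surface, whose fibres have the same Kodaira types as those of $X$, apart from the multiplicities. Let $C_1,C_2\subset J$ be the fibres corresponding to the double fibres. They are irreducible, and smooth or nodal.

Choose a birational morphism $\beta\colon J\to\mathbb P^2$. It blows up the nine base points of a pencil of cubics. Since $C_a\sim-K_J$ is irreducible, it maps isomorphically onto a cubic. We write $C_a$ also for its images on $\mathbb P^2$ and on the intermediate blow-ups, and put $C=C_1+C_2$.

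The two cubics meet in points $p_1,\dots,p_m$ which are smooth on both, with multiplicities $k_j$ adding up to nine. The curve $\beta^{-1}(p_j)$ is a chain. It consists of $k_j-1$ curves of square $-2$, disjoint from $C$, followed by a section $e_j$.

Let $X^\circ$ and $J^\circ$ be the unions of the smooth fibres. Let $\alpha\in\mathrm{Br}(J^\circ)$ be the obstruction to a Poincaré bundle on $X^\circ\times_{\mathbb P^1}J^\circ$, so that an $\alpha$-twisted Poincaré bundle exists [Ca]. The surface $X$ has a line bundle of degree two on the fibres. Its transform is a twisted bundle of rank two, so $2\alpha=0$.

**Lemma 3.3.1.** *On $J$, the class $\alpha$ is ramified exactly along $C_1$ and $C_2$. Its residue $\delta_a\in\mathbb C(C_a)^*/\mathbb C(C_a)^{*2}$ is unramified at the smooth points of $C_a$. If $C_a$ is nodal, $\delta_a$ is ramified at both preimages of the node.*

*Proof.* Let $K$ be an extension of $\mathbb C(\mathbb P^1)$. Then $\alpha$ vanishes on $J_K$ if and only if $X(K)\ne\emptyset$. Indeed, a point rigidifies the Poincaré bundle. Conversely, a Poincaré bundle identifies $X_K$ with some $\mathrm{Pic}^d(J_K)$, which has a point.

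Take for $K$ the completion $\mathbb C((s))$ at a point of $\mathbb P^1$. A non-multiple fibre has a component of multiplicity one. So $X(K)\neq\emptyset$, and $\alpha$ is unramified along that fibre.

At a double fibre $X(K)=\emptyset$. The Brauer group of $J_{\mathbb C[[s]]}$ is zero [Gr, Thm. 3.1]. By purity, $\alpha$ is ramified along $C_a$.

The curves $C_1$ and $C_2$ are disjoint on $J$, so reciprocity [AM, §3] shows that $\delta_a$ is unramified at smooth points. If $C_a$ is nodal, the remaining assertion follows because $\delta_a\neq1$ and the normalization is $\mathbb P^1$. $\square$

## 4. Derived categories of conic bundles

Let $B$ be $\mathbb P^2$, $J$, or an intermediate blow-up. We call a conic bundle over $B$ *adapted* if:

- its discriminant is $C$;
- its Brauer class is $\alpha$;
- it has corank two at the nodes of $C_1$ and of $C_2$, and corank one at all other points of $C$.

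By (C2), its singularities lie over $C_1\cap C_2$. Over a point of multiplicity $k$ there is exactly one, of the form $uv=x^2-y^{2k}$.

### 4.1. Conic bundles over $J$

**Theorem 4.1.1.** *Let $\mathcal B$ be the even Clifford algebra of an adapted conic bundle over $J$. There is an equivalence $D^b(X)\simeq D^b(J,\mathcal B)$ which sends $\mathcal O_x$ to a module $\mathcal P_x$ supported on the fibre over $\varphi(x)$.*

*Proof.* The conic bundle is smooth and $2K_J+C\sim0$. So the Serre functor is $\tau[2]$, and $\tau^2\simeq\mathrm{id}$.

**Step 1. One-dimensional modules.** At the generic point of any curve, $\mathcal B$ has a unique simple module, and it has length two over $\mathcal O_J$. Away from $C$ this follows from Tsen's theorem, and on $C_a$ from $\delta_a\ne1$. Thus $c_1(G)\in2\,\mathrm{Pic}\,J$ for every torsion module $G$.

The function $d(G)=\chi(\tau G)-\chi(G)$ is additive on torsion modules and vanishes on modules of finite length. So it depends only on the generic lengths of $G$, which $\tau$ preserves. Hence $d(G)=d(\tau G)=-d(G)$. It follows that $\tau$ preserves Hilbert polynomials and stability of torsion modules.

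**Step 2. A moduli space.** On $J^\circ$ write $\mathcal B=\mathcal End(\mathcal G)$, with $\mathcal G$ a twisted bundle of rank two. Tensoring $\mathcal G$ with the twisted Poincaré bundle gives a flat family of $\mathcal B$-modules $\mathcal P_x$ for $x\in X^\circ$. They are pairwise non-isomorphic, and $\tau\mathcal P_x\simeq\mathcal P_x$. Each corresponds to a line bundle on a smooth fibre, so it is stable and has $c_1=-2K_J$. After twisting by a section of $J$, we may assume $\chi_0:=\chi(\mathcal P_x)\ne0$.

Let $G$ be a pure module with these invariants. A nonzero proper saturated submodule has $c_1=2D$, where $D$ and $-K_J-D$ are nonzero and effective. There are finitely many such classes $D$. None is proportional to the primitive class $K_J$. Choose an ample $A$ such that $\chi_0(A\cdot D)/(A\cdot K_J)$ is not an integer for any of them. Then every $A$-semistable module with these invariants is stable.

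These modules have a moduli space $\mathfrak M$, with a twisted universal family [Si, Thm. 4.7]. It is projective: since $\mathcal B$ is coherent, Langton's argument [HL, Thm. 2.B.1] applies unchanged. Let $X'\subset\mathfrak M$ be the closure of the image of $X^\circ$. It is a surface birational to $X$.

**Step 3. Smoothness.** The functor $\tau$ acts on $\mathfrak M$ and fixes $X'$ pointwise. For $x,y\in X'$, stability and Serre duality show that $\mathrm{Hom}(\mathcal P_x,\mathcal P_y)$ and $\mathrm{Ext}^2(\mathcal P_x,\mathcal P_y)$ are $\mathbb C$ if $x=y$, and are zero otherwise.

The number $\chi(\mathcal P_x,\mathcal P_y)$ is constant, and it vanishes when the supports are disjoint. So $\mathrm{Ext}^1(\mathcal P_x,\mathcal P_y)$ is zero for $x\neq y$ and two-dimensional for $x=y$. The latter space is the tangent space of $\mathfrak M$, hence $X'$ is smooth. The twist of the universal family is trivial on a dense open subset of $X'$, and therefore on all of $X'$.

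**Step 4. The equivalence.** By (C3) and Theorem 2.1.2 (1), the universal family gives a fully faithful functor $D^b(X')\to D^b(J,\mathcal B)$ with admissible image. Since $\tau\mathcal P_x\simeq\mathcal P_x$, the two orthogonals of the image coincide. So the image is an orthogonal direct summand.

The modules $\mathcal B(nA)$ are indecomposable, because $\mathcal B$ is generically a division algebra. They are linked by nonzero maps and have zero right orthogonal. Hence $D^b(J,\mathcal B)$ is indecomposable, and the functor is an equivalence.

Now $\tau^2\simeq\mathrm{id}$ gives $2K_{X'}\sim0$. Thus $X'$ is minimal, and the birational map $X\dashrightarrow X'$ is an isomorphism. The assertion about supports holds on $X^\circ$, and so everywhere by flatness. $\square$

### 4.2. Conic bundles over $\mathbb P^2$

**Proposition 4.2.1.** *An adapted conic bundle $\pi\colon T\to\mathbb P^2$ has nine double points, possibly infinitely near. A sequence of Atiyah flops connects $\widetilde T$ with an adapted conic bundle $T^J\to J$, and*
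$$\mathcal D_T/\pi^*D^b(\mathbb P^2)\simeq D^b(X).$$

*Proof.* The number of double points is $\sum k_j=9$. Let $T\to B$ be adapted, with form $q\colon\mathsf S^2\mathcal E\to\mathcal L$. Let $B'\to B$ be the blow-up of a point $p\in C_1\cap C_2$, with exceptional curve $e$. Define
$$\mathcal E':=\ker\bigl(\mathcal E_{B'}\to(\mathcal E_p/\operatorname{rad}q_p)\otimes\mathcal O_e\bigr).$$
The form $q$ induces a form $\mathsf S^2\mathcal E'\to\mathcal L(-2e)$. If $q=uv-g(x,y)w^2$ near $p=(0,0)$, and $\epsilon$ is an equation of $e$, the new form is $u'v'-(g/\epsilon^2)w'^2$. It defines an adapted conic bundle $T'\to B'$. The birational map to $T$ is $(u:v:w)=(\epsilon u':\epsilon v':w')$.

Let $T_1$ be the blow-up of $T$ at the singular point $x=y=u=v=0$. We claim that $T_1\dashrightarrow T'$ is the Atiyah flop of the strict transforms of the two lines over $p$. Away from these two curves, the formula above identifies $T_1$ with the complement in $T'$ of the two curves $\epsilon=w'=u'v'=0$.

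Near the first line put $u=1$, so that $v=gw^2$. Then $T_1$ has the charts $(x,y,w)$ and $(1/w,xw,yw)$, while $T'$ has the charts $(x,y/x,xw)$ and $(x/y,y,yw)$. These are the two small resolutions of $x\cdot(yw)=y\cdot(xw)$. The second line is symmetric, and the claim follows.

The flop takes place in the smooth loci, so it lifts to $\widetilde T'\dashrightarrow\widetilde T$. The pull-back of $\mathcal O(e)$ has degree $-1$ on the flopping curves of $\widetilde T'$. Its strict transform is $\mathcal O(E_1)$, where $E_1$ comes from $T_1\to T$. The flop functor therefore sends $\mathcal O(e)$ to $\mathcal O(E_1)$. It also matches the pull-backs from $B$, and the sheaves $\mathcal O_{E_i}(E_i)$ for $i\ge2$.

The category $D^b(B')$ is generated by $D^b(B)$ and $\mathcal O(e)$. Hence
$$\mathcal D_{T'}/D^b(B')\simeq\mathcal D_T/D^b(B).$$
After nine steps we reach $J$, and we conclude by (C3) and Theorem 4.1.1. $\square$

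Let $\mathcal B$ and $\mathcal B^J$ be the even Clifford algebras of $T$ and $T^J$. Put $D=K_{J/\mathbb P^2}$. Over an analytic neighbourhood of $p_j$, the construction gives
$$\mathcal B^J=\begin{pmatrix}\mathcal O\varepsilon_+&\mathcal O(D)\\ \mathcal O(D)&\mathcal O\varepsilon_-\end{pmatrix}. \tag{4.1}$$
Here the idempotents $\varepsilon_\pm$ come from $\mathcal B$ and correspond to the two sheets of the double cover of $C$. The off-diagonal terms are multiplied by means of the equation of $C\subset J$. Since $R\beta_*\mathcal O(D)=\mathcal O$, we obtain
$$R\beta_*\mathcal B^J=\mathcal B. \tag{4.2}$$

## 5. Symmetric determinantal equations of the two cubics

### 5.1. The two shapes

If $C_a$ is smooth, let $\eta_a$ be the line bundle of order two defined by $\delta_a$. If $C_a$ is nodal, with normalization $\nu$, let $\eta_a=\nu_*\mathcal O_{\mathbb P^1}(-1)$. In both cases $H^0(\eta_a)=0$. There is a perfect symmetric pairing $\eta_a\times\eta_a\to\mathcal O_{C_a}$, which represents $\delta_a$ at the generic point by Lemma 3.3.1.

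A *gluing* is an isometry $\gamma$ between the restrictions of $\eta_1$ and $\eta_2$ to the scheme $C_1\cap C_2\subset\mathbb P^2$. There are two choices at each $p_j$, hence $2^{m-1}$ gluings up to sign. A gluing defines a sheaf $\eta\subset\eta_1\oplus\eta_2$ on $C$ with a perfect symmetric pairing to $\mathcal O_C$. This sheaf is invertible except at the nodes of $C_1$ and of $C_2$.

**Proposition 5.1.1.** *For each gluing, $\eta(3)$ is the cokernel of a symmetric map $M\colon\mathcal F\to\mathcal F^\vee$ on $\mathbb P^2$, where*

(I) $\mathcal F=\mathcal O(-1)\oplus\mathcal O(-2)$, *or*

(II) $\mathcal F=\mathcal O(-1)^3\oplus\mathcal O^l$ *with $l\in\{0,1\}$, and $M$ vanishes on $\mathcal O^l\times\mathcal O^l$.*

*The determinant of $M$ defines $C$, and the nondegenerate part of $M$ over $\mathbb C(C_a)$ has discriminant $\delta_a$.*

*Proof.* The first step is the argument of [Be, Thm. B]. The module $\bigoplus_nH^0(\eta(n))$ has a minimal free resolution of length one. The isomorphism $\eta\simeq\mathcal Ext^1(\eta,\mathcal O(-6))$ lifts to a map from this resolution to its dual. Average the lift with its transpose. The result is still a lift, and it is an isomorphism by minimality. So we get a symmetric minimal resolution
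$$0\to\bigoplus\mathcal O(d_j-6)\xrightarrow{\,M\,}\bigoplus\mathcal O(-d_j)\to\eta\to0,$$
in which the pairing on $\eta$ is given by the adjugate of $M$. This proves the last sentence of the proposition.

Since $H^0(\eta)=0$, all $d_j\ge1$. By minimality, the entry $M_{ij}$ vanishes when $d_i+d_j\ge6$, so all $d_j\le4$. Let $n_d$ be the number of indices with $d_j=d$. Taking degrees gives $2n_1+n_2-n_4=3$.

The summands with $d_j\ge3$ span an isotropic subbundle of rank $r=n_3+n_4$. If the size of $M$ were at most $2r$, its determinant would be zero or a square. Suppose the size were $2r+1$. Over $\mathbb C(C_1)$, the isotropic subspace cannot contain the radical, since $\det M$ is reduced. So the nondegenerate part would be hyperbolic, contradicting $\delta_1\ne1$. Therefore $n_1+n_2\ge r+2$, which means $n_1+n_3\le1$.

A row with $d_j=4$ now has at most one nonzero entry. That entry is linear and off the diagonal, so its square would divide $\det M$. Thus $n_4=0$, and the two shapes remain. $\square$

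Since $\mathrm{Br}\,\mathbb P^2=0$, a Brauer class is determined by its residues. So in shape (I) the form $\langle1\rangle\perp M$ is adapted.

In shape (II) with $l=1$, the last row of $M$ is a bilinear form $b_4$ on $\mathbb C^3\times\mathbb C^3$. It has rank at least two, since otherwise a square would divide $\det M$.

*Remark.* In shape (I), let $q_2,q_3,q_4$ be the entries of $M$. The conic bundle is then the blow-up of a double point of the quartic double solid $w^2=q_2t^2+2q_3t+q_4$. This is the construction of [AM].

### 5.2. Existence of the second shape

**Lemma 5.2.1.** *Let $\mathcal V$ be $\mathcal O(-1)\oplus\mathcal O(-2)$ or $\Omega$. Let $M_0\colon\mathsf S^2\mathcal V\to\mathcal O$ be a form such that $\langle1\rangle\perp M_0$ is adapted. Then the module $\mathcal B^J$ corresponds, under Theorem 4.1.1, to an object satisfying the hypotheses of Lemma 3.1.2.*

*Proof.* By (4.2),
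$$\mathrm{Hom}^\bullet(\mathcal B^J,\mathcal B^J)=H^\bullet(\mathbb P^2,\mathcal O\oplus\mathcal V\oplus\mathcal O(-3)),$$
which has the required dimensions. Serre duality gives a nonzero map $\psi\colon\mathcal B^J\to\tau\mathcal B^J$. It is generically invertible, because $\mathcal B^J$ is generically a division algebra. So $\tau(\psi)\circ\psi$ is a nonzero scalar, and $\psi$ is an isomorphism. $\square$

**Proposition 5.2.2.** *Some gluing has shape (II).*

*Proof.* Suppose that every gluing $\gamma$ has shape (I). Let $\mathcal B_\gamma$ be the algebra on $J$ obtained from $\langle1\rangle\perp M$. We derive a contradiction to Proposition 3.2.1 (b).

**Step 1. A common category.** The algebras $\mathcal B_\gamma$ are orders in the same quaternion algebra. They are maximal, since they are locally free and maximal at all points of codimension one.

For two of them, $\mathcal B$ and $\mathcal B'$, the bimodule $\mathcal N=(\mathcal B'\mathcal B)^{\vee\vee}$ is locally free over $\mathcal O_J$. Thus $\mathcal Ext^{i}_{\mathcal B}(\mathcal N,\omega_{\mathcal B})=0$ for $i>0$. As the global dimension is finite, $\mathcal N$ is locally projective over $\mathcal B$, and likewise over $\mathcal B'$. By maximality, each algebra is the endomorphism algebra of $\mathcal N$ over the other. So $\mathcal N$ gives an $\mathcal O_J$-linear Morita equivalence.

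Identify all the module categories in this way, and identify their derived category with $D^b(X)$. The free $\mathcal B_\gamma$-module of rank one becomes an object $\mathcal N_\gamma$. For any module $G$, the number $\chi(\mathcal N_\gamma,G)$ is the Euler characteristic of $G$ viewed as a $\mathcal B_\gamma$-module. By Lemmas 5.2.1 and 3.1.2, $\mathcal N_\gamma$ has even rank on $X$, and
$$\lambda_\gamma:=\bar c(\mathcal N_\gamma)\in\Delta .$$

**Step 2. The classes $\lambda_\gamma$ lie in one set $\mathcal H(f,\Sigma)$.** Let $S$ be a simple module at a smooth point of $C_1$. On $X$ it is supported on an irreducible half-fibre, so $\bar c(S)$ is a multiple of $f$. Since $\chi(\mathcal N_\gamma,S)=1$, formula (3.1) gives $\bar c(S)=f$ and $\lambda_\gamma\cdot f=1$.

Let $\Gamma$ be one of the $9-m$ curves of square $-2$ contracted by $\beta$. The algebras are Azumaya near $\Gamma$, and by (4.1) they restrict to $\mathrm{Mat}_2(\mathcal O_\Gamma)$. Let $G_\Gamma$ be a module corresponding to a line bundle on $\Gamma$. It satisfies the hypotheses of Lemma 3.1.2, and on $X$ it is supported on a fibre. Hence $\bar c(G_\Gamma)\in\Delta\cap f^\perp$.

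Let $\Sigma$ be the set of these classes. It is small: for $m\ge2$ it has at most seven elements, and for $m=1$ it is a chain, because $\chi(G_\Gamma,G_{\Gamma'})=-\Gamma\cdot\Gamma'$. As a $\mathcal B_\gamma$-module, $G_\Gamma$ is a sum of two isomorphic line bundles. So $\chi(\mathcal N_\gamma,G_\Gamma)$ is even, and $\lambda_\gamma\in\mathcal H(f,\Sigma)$.

**Step 3. The set $\mathcal H(f,\Sigma)$ has $2^{m-1}$ elements.** We first show that $f$ and the $\bar c(G_\Gamma)$ are linearly independent. A relation $\sum a_\Gamma\bar c(G_\Gamma)+af=0$ lifts to a relation
$$\sum a_\Gamma[G_\Gamma]+a[S]=b[\mathcal P_x]+2w$$
in the numerical Grothendieck group of $X$. The class $w$ has rank zero on $J$, so its first Chern class on $J$ is even. Taking half the first Chern class on $J$ gives
$$\sum a_\Gamma\Gamma\equiv bK_J\pmod{2\,\mathrm{Pic}\,J}.$$
Intersecting with $h$ shows that $b$ is even. The curves $\Gamma$ are part of a basis of $\mathrm{Pic}\,J$, so all $a_\Gamma$ are even. Then $a$ is even too.

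Consequently $2^m$ vectors $\lambda$ satisfy $\lambda\cdot f=1$ and $\lambda\perp\Sigma$. For each of them, exactly one of $\lambda$ and $\lambda+f$ is anisotropic.

**Step 4. The class $\lambda_\gamma$ determines $\pm\gamma$.** By (C1), the simple modules over the smooth points of $C_a$ form an irreducible double cover $\widetilde C_a$. This cover is preserved by the Morita equivalences. It is isomorphic to the cover defined by $\eta_a$, uniquely up to the covering involution.

The double cover of $C$ defined by $\langle1\rangle\perp M$ is that of $\eta$, since both are given by the adjugate of $M$. So the idempotents $\varepsilon_\pm$ in (4.1) match the two points of $\widetilde C_1$ on $e_j$ with the two points of $\widetilde C_2$ on $e_j$. Taken over all $j$, these matchings are the gluing $\gamma$, up to an overall sign.

For each $j$, fix a module $G_j$ which is a vector bundle of rank two on $e_j$. As a $\mathcal B_\gamma$-module it is a sum of line bundles $L_\pm=G_j\varepsilon_\pm$, with maps
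$$\phi_\pm\colon L_\pm(-1)\to L_\mp .$$
Their product has simple zeros at $e_j\cap C_1$ and $e_j\cap C_2$, and no other zeros. At each of these two points, $G_j$ has a unique simple quotient. It lies on the sheet $\varepsilon_\mp$ when $\phi_\pm$ vanishes at the point.

The map $\phi_+$ has $\deg L_--\deg L_++1$ zeros. Therefore $\chi(\mathcal N_\gamma,G_j)$ is odd exactly when $\gamma$ matches the two simple quotients of $G_j$.

On $X$, the object $G_j$ has rank $\chi(G_j,\mathcal P_x)=\pm1$, so $[G_j]-[G_1]$ has even rank. By (3.1), $\lambda_\gamma$ determines the parities of the differences $\chi(\mathcal N_\gamma,G_j)-\chi(\mathcal N_\gamma,G_1)$. It therefore determines $\gamma$ up to sign.

By Steps 2–4, the classes $\lambda_\gamma$ exhaust $\mathcal H(f,\Sigma)$. They all lie in $\Delta$, which contradicts Proposition 3.2.1 (b). $\square$

**Proposition 5.2.3.** *If $X$ contains no smooth rational curve, then $m=9$, and $l=0$ for every gluing of shape (II).*

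*Proof.* All fibres of $X$, and hence of $J$, are irreducible. So $m=9$, and $C$ has only ordinary nodes.

Suppose that $l=1$. The kernel $\mathcal V$ of $b_4\colon\mathcal O(-1)^3\to\mathcal O$ is $\Omega$ if $b_4$ has rank three, and is $\mathcal O(-1)\oplus\mathcal O(-2)$ if it has rank two. Put $M_0=M|_{\mathcal V}$. Away from at most one point, $M$ is locally the sum of $M_0$ and a hyperbolic plane. Hence $\langle1\rangle\perp M_0$ has discriminant $C$ and class $\alpha$. By (C2), its corank at a node of $C$ is determined by $\alpha$, so it is adapted. Lemmas 5.2.1, 3.1.2 and 3.1.1 now produce a smooth rational curve on $X$, a contradiction. $\square$

## 6. Birational geometry of the Gushel–Mukai threefold

### 6.1. A normal form

Fix a gluing of shape (II). Let $y\in\mathbb C^3$ be the coordinates of $\mathbb P^2$. Let $z\in\mathbb C^3$ be the fibre coordinates of $\mathcal O(-1)^3$, and let $u_4$ be that of $\mathcal O$ if $l=1$. Then
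$$M=A(y,z)+2l\,u_4\,b_4(y,z),$$
where $A$ has bidegree $(2,2)$. For fixed $z$, this is a quadratic form in $y$ and, if $l=1$, in $u_4$. Let $g^*(z)$ be its determinant, which is a sextic.

**Lemma 6.1.1.** *On a general line $\ell\subset\mathbb P^2_z$, the sextic $g^*$ has six simple zeros.*

*Proof.* The equation $M=0$ defines a family of quadrics $\mathcal Q$ over $\mathbb P^2_y$ and a family $\mathcal Q^*$ over $\mathbb P^2_z$. They coincide where $y\ne0$ and $z\neq0$. By (C2), $\mathcal Q$ has finitely many singular points.

If $l=1$, the family $\mathcal Q^*$ also contains the section $y=0$. A point of this section is singular only if $b_4(\cdot,z)=0$, which happens for at most one point of $\mathbb P^2_z$. So $\mathcal Q^*$ has finitely many singular points, and by Bertini's theorem it is smooth over a general line $\ell$.

Smoothness means that, at each point of $\ell$, the derivative of the form has no zero on the projectivized radical. Hence the radical has dimension at most one, and the determinant has only simple zeros. $\square$

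The next lemma is a statement on sums of squares on a variety of minimal degree (compare [BPSV]). We need it for a specific form, so we give a proof.

**Lemma 6.1.2.** *On $\mathbb P^2_y\times\ell$ there are bilinear forms $b_1,\dots,b_{4-l},b'$ such that*
$$A+b_1^2+\dots+b_{4-l}^2+2l\,b'b_4=0,$$
*and $b_1,\dots,b_4$ have no common zero.*

*Proof.* Let $\mathcal V=\mathcal O_\ell(-1)^3$ if $l=0$. If $l=1$, let $\mathcal V$ be the kernel of the surjection $b_4\colon\mathcal O_\ell(-1)^3\to\mathcal O_\ell$. In both cases $\mathcal V$ has degree $-3$ and no sections, and $A|_{\mathcal V}$ has determinant $g^*$.

Give $\mathcal V'=\mathcal V\oplus\mathcal O_\ell(-3)$ the form $A\perp g^*$. Since $\mathcal O_\ell(-2)\simeq\omega_\ell$, the residues of the inverse form make
$$H^0\bigl((\mathcal V'^\vee/\mathcal V')(-1)\bigr)$$
an orthogonal sum of six nondegenerate planes. Each plane is the sum of two anisotropic lines, one from each summand of $\mathcal V'$. The space $\mathbb L=H^0(\mathcal V'^\vee(-1))$ injects into this sum, and it is isotropic by the residue theorem.

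We can choose an isotropic line in each plane so that the sum of the six lines meets $\mathbb L$ trivially. Indeed, one of the two isotropic lines $I$ of the first plane is not contained in $\mathbb L$. Pass to $I^\perp/I$ and continue by induction.

The six lines define a bundle $\mathcal W$ with $\mathcal V'\subset\mathcal W\subset\mathcal V'^\vee$, on which the form is regular and nondegenerate. It has degree zero and $H^0(\mathcal W(-1))=0$. So it is trivial of rank $4-l$, with a constant form. Because the chosen lines are isotropic, $\mathcal V$ is a subbundle of $\mathcal W$.

Diagonalizing the constant form, we get sections $b_1,\dots,b_{4-l}$ of $\mathcal V^\vee$ without common zero on $\mathbb P(\mathcal V)$, such that $A+\sum b_i^2$ vanishes on $\mathbb P(\mathcal V)$. They lift to bilinear forms. If $l=1$, then $A+\sum b_i^2$ is divisible by $b_4$. $\square$

Choose coordinates $z=(z_0,z')$ with $z'=(z_1,z_2)$ and $\ell=\{z_0=0\}$. Extend the forms of Lemma 6.1.2 to all $z$. Put
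$$Q(u)=u_1^2+\dots+u_{4-l}^2,\qquad u\in\mathbb C^4 .$$
In $M+Q(u)$, substitute $u_i+b_i$ for $u_i$ when $i\le4-l$. If $l=1$, also substitute $u_4+b'$ for $u_4$. The result is
$$\widehat M=Q(u)+2\sum_{i=1}^4u_ib_i(y,z)+\widehat A(y,z),$$
where $\widehat A$ is divisible by $z_0$. We may therefore write
$$\widehat M=\widehat Q(u,z_0y)+2\,z'\,N(u,z_0y)\,y. \tag{6.1}$$
Here $N(u,x)$ is a $2\times3$ matrix of linear forms in $(u,x)\in\mathbb C^4\oplus\mathbb C^3$, and $\widehat Q(u,x)$ is a quadratic form with $\widehat Q(u,0)=Q(u)$.

Lemma 6.1.2 gives the following property:

$(*)$ for $y\neq0$ and $z'\ne0$, the linear form $u\mapsto z'N(u,0)y$ is nonzero.

Moreover $u\mapsto N(u,0)$ is injective, because three bilinear forms always have a common zero on $\mathbb P^2\times\mathbb P^1$.

### 6.2. The threefolds $T$ and $Y$

In $\mathbb P(\mathcal O^4\oplus\mathcal O(-1))\to\mathbb P^2_y$, with fibre coordinates $(u:z_0)$, define
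$$T:=\{N(u,z_0y)\,y=0,\ \ \widehat Q(u,z_0y)=0\}.$$
By $(*)$, the first two equations cut out a $\mathbb P^2$-bundle. So $T$ is given by a form $q$ of rank three. By (6.1), $\widehat M$ is locally the sum of $q$ and two hyperbolic planes. It is also isometric to the sum of $M$ and a constant nondegenerate form. Hence $q$ and $M$ have the same discriminant curve, the same coranks and the same residues. Thus **$T$ is an adapted conic bundle**.

Write $\mathbb C^5=\mathbb C^2\oplus\mathbb C^3$. The Plücker coordinates then consist of a scalar $t$, a $2\times3$ matrix $N$ with rows $N_1,N_2$, and a vector $x\in\wedge^2\mathbb C^3\simeq\mathbb C^3$. The equations of $\mathrm G(2,5)$ are
$$Nx=0,\qquad tx=N_1\times N_2 .$$
The formula $N=N(u,x)$ defines a linear subspace $\mathbb P^7\subset\mathbb P^9$ with coordinates $(t,u,x)$. We set
$$Y:=\mathrm G(2,5)\cap\mathbb P^7\cap\{\widehat Q(u,x)=0\}.$$
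Let $y_0=(1:0:0)\in Y$, and let $Y_1$ be the blow-up of $Y$ at $y_0$.

**Proposition 6.2.1.** *$Y$ is a Gushel–Mukai threefold, and $y_0$ is a singularity of type A with tangent cone $Q(u)=0$. The threefolds $Y_1$ and $T$ are related by the Atiyah flop of six curves in their smooth loci.*

*Proof.* Near $y_0$ put $t=1$. The equation $x=N_1\times N_2$ expresses $x$ as a function of $u$ of order at least two, and it implies $Nx=0$. So $Y$ is locally a hypersurface in $\mathbb C^4_u$ with tangent cone $Q$, which has rank $4-l\ge3$.

Consider $\overline G=\{Nx=0\}\subset\mathbb P^8$ and its subvariety
$$\mathsf S=\{x=0,\ \operatorname{rank}N=1\}\simeq\mathbb P^1\times\mathbb P^2 .$$
There are two morphisms to $\overline G$. The first is the projection $G_1\to\overline G$ from the blow-up of $\mathrm G(2,5)$ at $y_0$. The second is
$$G^+=\{(y;N:z_0)\mid Ny=0\}\to\overline G,\qquad x=z_0y .$$
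Both are isomorphisms outside $\mathsf S$, since $t\in\mathbb P^1$ and $[y]$ are determined as soon as $x\ne0$ or $\operatorname{rank}N=2$.

Near a point of $\mathsf S$, row and column operations bring $N$ to the form
$$\begin{pmatrix}1&0&0\\0&a&b\end{pmatrix}.$$
So $\overline G$ is locally the product of $\mathsf S$ with the node $ax_2+bx_3=0$. On $G_1$ we have $t=a/x_3=-b/x_2$. On $G^+$ we have
$$y=(0:y_2:y_3),\qquad(y_2:y_3)=(x_2:x_3)=(b:-a). \tag{6.2}$$
These are the two small resolutions of the node.

Let $\overline Y\subset\overline G$ be cut out by the two linear equations of $\mathbb P^7$ and by $\widehat Q$. Its preimage in $G^+$ is $T$. Its preimage in $G_1$ is $Y_1$, because the initial forms of the three equations at $y_0$ are a regular sequence. We show that these three equations meet $\mathsf S$ transversally.

The two linear equations cut out on $\mathsf S$ the scheme $\{(z',u)\mid z'N(u,0)=0\}$. By $(*)$, for each $z'$ the $3\times4$ matrix of the map $u\mapsto z'N(u,0)$ has rank three. So this scheme is isomorphic to $\ell$, and $u=u(z')$ is the vector of maximal minors of that matrix.

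Up to sign, $Q(u(z'))$ is the determinant of $Q$ bordered by this matrix. That is the determinant of $\widehat M|_{z_0=0}$ as a form in $(u,y)$. The substitution defining $\widehat M$ is unipotent in $(u,y)$, so this determinant is a nonzero multiple of $g^*|_\ell$. By Lemma 6.1.1 it has six simple zeros.

Thus $\overline Y$ meets $\mathsf S$ in six points. Near each of them $\overline Y$ is isomorphic to the node, and $Y_1$ and $T$ are its two small resolutions. It follows that $Y$ is an irreducible threefold with isolated singularities, and that $y_0$ is of type A. $\square$

## 7. Proof of Theorem 1.2.1

Choose a gluing of shape (II) by Proposition 5.2.2, and construct $T$ and $Y$ as in Section 6. Let $H$ be the hyperplane class of $Y$, and $E_0\subset Y_1$ the exceptional divisor.

**Step 1. Singularities and the Brauer group.** The singularities of $Y_1$ are those of $T$. By Proposition 4.2.1, $Y$ has only singularities of type A, and has $1+9$ double points. If $X$ contains no smooth rational curve, then $l=0$ and $m=9$ by Proposition 5.2.3. In that case $y_0$ is an ordinary double point, and $Y_1$ has nine ordinary double points away from $E_0$. This proves (3).

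The threefold $\widetilde Y$ is connected by flops to $T^J$. Since $\delta_a\neq1$, the preimage in $T^J$ of each irreducible curve on $J$ is irreducible. So the Picard number of $T^J$, and hence of $\widetilde Y$, is $10+1$. There are ten exceptional prime divisors over $Y$, so the class group of $Y$ has rank one.

For the Brauer group we use the argument of [AM]. By the exact sequence of [AM, §3], there is a class $\alpha_1\in\mathrm{Br}\,\mathbb C(J)$ with residue $\delta_1$ along $C_1$ and no other residue. Its pull-back to $T^J$ is unramified, because $\delta_1$ becomes a square on the preimage of $C_1$. The pull-back is nonzero, because the kernel of $\mathrm{Br}\,\mathbb C(J)\to\mathrm{Br}\,\mathbb C(T^J)$ is $\{0,\alpha\}$. This proves (1).

**Step 2. A mutation on $T$.** Let $\overline H$ be the hyperplane class of $\overline Y$. On $Y_1$ we have $-K_{Y_1}=H-E_0=\overline H$, so $-K_T=\overline H$. The divisor $E^+=\{z_0=0\}\subset T$ is the strict transform of $E_0$, and its class is $\overline H-h$.

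By Proposition 4.2.1 and Beilinson's collection on $\mathbb P^2$,
$$\mathcal D_T=\langle\mathcal O(-h),\ \mathcal K,\ \Omega(h),\ \mathcal O\rangle,\qquad\mathcal K\simeq D^b(X).$$
Move $\mathcal O(-h)$ to the right end. By Lemma 2.1.1 it becomes $\mathcal O(-h-K_T)=\mathcal O(E^+)$, up to shift. Therefore
$$\mathcal D_T/\langle\Omega(h),\mathcal O,\mathcal O(E^+)\rangle\simeq D^b(X). \tag{7.1}$$

**Step 3. The flop.** The flop of Proposition 6.2.1 lifts to $\widetilde T\dashrightarrow\widetilde Y$. The flop functor matches the nine sheaves $\mathcal O_{E_i}(E_i)$, so it gives an equivalence $\mathcal D_T\simeq\mathcal D_{Y_1}$. On the flopping curves of $T$, the classes $h$ and $E^+$ have degrees $1$ and $-1$. Hence $\mathcal O\mapsto\mathcal O$ and $\mathcal O(E^+)\mapsto\mathcal O(E_0)$.

We claim that $\Omega(h)\mapsto\mathcal U(E_0)$. The bundle $\Omega(h)\subset\mathbb C^3\otimes\mathcal O$ is the kernel of $y$. By (6.2), it is isomorphic to $\mathcal O\oplus\mathcal O(-h)$ over a neighbourhood of each of the six nodes of $\overline Y$. So its image is a vector bundle, and it suffices to identify this bundle away from the flopping curves.

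The projection $\mathcal U\to\mathbb C^3\otimes\mathcal O$ vanishes at $y_0$. It therefore induces a map $\mathcal U(E_0)\to\mathbb C^3\otimes\mathcal O$ on $Y_1$. Away from the flopping curves, the second exterior power of this map is $x/z_0=y$, which vanishes nowhere. So there it identifies $\mathcal U(E_0)$ with the kernel of $y$. This proves the claim.

Now (7.1) becomes
$$\mathcal D_{Y_1}/\langle\mathcal U(E_0),\mathcal O,\mathcal O(E_0)\rangle\simeq D^b(X). \tag{7.2}$$

**Step 4. Conclusion.** The Koszul resolution of $\mathcal O_Y$ on $\mathrm G(2,5)$ involves only the line bundles $\mathcal O(-i)$ with $0\le i\le4$. The collection $(\mathcal U(i),\mathcal O(i))_{0\le i\le4}$ on $\mathrm G(2,5)$ is exceptional. So $(\mathcal U,\mathcal O)$ is an exceptional pair on $Y$, as in the smooth case [KP1].

Since $\mathcal U|_{E_0}$ is trivial, there are exact sequences
$$0\to\mathcal O\to\mathcal O(E_0)\to\mathcal O_{E_0}(E_0)\to0,\qquad 0\to\mathcal U\to\mathcal U(E_0)\to\mathcal O_{E_0}(E_0)^{\oplus2}\to0 .$$
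They show that
$$\langle\mathcal U(E_0),\mathcal O,\mathcal O(E_0)\rangle=\langle\mathcal O_{E_0}(E_0),\mathcal U,\mathcal O\rangle .$$
By definition, $\mathcal D_{Y_1}=\langle\mathcal O_{E_0}(E_0),\mathcal D_Y\rangle$. So (7.2) gives $\mathcal D_Y/\langle\mathcal U,\mathcal O\rangle\simeq D^b(X)$, that is,
$$\mathcal D_Y=\langle\Phi(D^b(X)),\ \mathcal U,\ \mathcal O\rangle$$
for a fully faithful functor $\Phi\colon D^b(X)\to D^b(\widetilde Y)$. It is a Fourier–Mukai functor by Orlov's theorem [Or]. This proves (2) and completes the proof of Theorem 1.2.1. $\square$

## References

[AM] M. Artin and D. Mumford, *Some elementary examples of unirational varieties which are not rational*, Proc. London Math. Soc. 25 (1972).

[Be] A. Beauville, *Determinantal hypersurfaces*, Michigan Math. J. 48 (2000).

[BPSV] G. Blekherman, D. Plaumann, R. Sinn and C. Vinzant, *Low-rank sum-of-squares representations on varieties of minimal degree*, Int. Math. Res. Not. (2019).

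[BO] A. Bondal and D. Orlov, *Semiorthogonal decomposition for algebraic varieties*, arXiv:alg-geom/9506012.

[BCW] L. Borisov, V. Chan and C. Wang, *Derived partners of Enriques surfaces*, arXiv:2108.07768.

[Br] T. Bridgeland, *Fourier–Mukai transforms for elliptic surfaces*, J. reine angew. Math. 498 (1998).

[Ca] A. Căldăraru, *Derived categories of twisted sheaves on Calabi–Yau manifolds*, thesis, Cornell University, 2000.

[CD] F. Cossec and I. Dolgachev, *Enriques surfaces I*, Birkhäuser, 1989.

[DIM] O. Debarre, A. Iliev and L. Manivel, *On nodal prime Fano threefolds of degree 10*, arXiv:1004.4724.

[Gr] A. Grothendieck, *Le groupe de Brauer III*, in Dix exposés sur la cohomologie des schémas, North-Holland, 1968.

[GRZ] K. Grzelakowski, M. Rampazzo and S. Zhang, *Categorical resolutions and birational geometry of nodal Gushel–Mukai varieties*, arXiv:2602.14109.

[HT] S. Hosono and H. Takagi, *Derived categories of Artin–Mumford double solids*, arXiv:1506.02744.

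[HL] D. Huybrechts and M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge University Press, 2010.

[IKP] A. Iliev, L. Katzarkov and V. Przyjalkowski, *Double solids, categories and non-rationality*, arXiv:1102.2130.

[IK] C. Ingalls and A. Kuznetsov, *On nodal Enriques surfaces and quartic double solids*, arXiv:1012.3530.

[K1] A. Kuznetsov, *Derived categories of quadric fibrations and intersections of quadrics*, Adv. Math. 218 (2008).

[K2] A. Kuznetsov, *Embedding derived categories of Enriques surfaces in derived categories of Fano varieties*, Izv. Math. 83 (2019).

[KP1] A. Kuznetsov and A. Perry, *Derived categories of Gushel–Mukai varieties*, Compos. Math. 154 (2018).

[KP2] A. Kuznetsov and A. Perry, *Categorical joins*, J. Amer. Math. Soc. 34 (2021).

[LNSZ] C. Li, H. Nuer, P. Stellari and X. Zhao, *A refined derived Torelli theorem for Enriques surfaces*, arXiv:1912.04332.

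[Ni] V. Nikulin, *On a description of the automorphism groups of Enriques surfaces*, Soviet Math. Dokl. 30 (1984).

[Or] D. Orlov, *Equivalences of derived categories and K3 surfaces*, J. Math. Sci. 84 (1997).

[Re] J. V. Rennemo, *The homological projective dual of $\mathrm{Sym}^2\mathbb P(V)$*, arXiv:1509.04107.

[Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).

[Tu] F. Tufo, *On the Fano dimension of an Enriques surface*, arXiv:2602.03385.
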